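\documentclass[reqno,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{nremark}{Notational Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
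\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}

\title{Edge and Cusp Universality for Polynomials\\ in Unitarily Invariant Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a self-adjoint polynomial in independent Haar-conjugated Hermitian matrices whose limiting spectral measures have, for example, power law behavior with exponents in $(-1,1)$. We prove that every point of the limiting spectrum at which the density vanishes is a square root edge or a cubic root cusp, and that the eigenvalues near it converge to the Airy or the Pearcey process. If the polynomial is not composite, only finitely many energies are excluded. In particular, the extreme eigenvalues of $A^{1/2}UBU^{*}A^{1/2}$ follow the Tracy--Widom law. At a cusp the proof rests on a hierarchy of third order loop equations, which we show to characterize the Pearcey process.
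\end{abstract}

\section{Introduction}

By Voiculescu's theorem \cite{Voi}, the spectral distribution of a self-adjoint polynomial $p(X_1,\dots,X_n)$ in independent unitarily invariant matrices converges to the law of the same polynomial in free variables. The models $A+UBU^*$ and $A^{1/2}UBU^*A^{1/2}$ give the free additive and multiplicative convolutions. For the latter, Ji \cite{Ji} proved that the density vanishes like a square root at both edges when the two factors are Jacobi measures on $(0,\infty)$ with exponents in $(-1,1)$. A result of this type is the deterministic half of a prediction about eigenvalues. A square root edge should carry the Airy process and the Tracy--Widom law \cite{TW1}. A cubic root cusp, where two components of the support meet, should carry the Pearcey process \cite{BrH,TW2}. In this paper we prove this prediction for general polynomials.

For the additive model, bulk universality is due to Che and Landon \cite{CL}, edge rigidity to Bao, Erd\H{o}s and Schnelli \cite{BES}, and the Tracy--Widom law to Ji and Park \cite{JP}; see also Ahn \cite{Ahn}. For the multiplicative model, Ding and Ji \cite{DJ} proved local laws at the edge. For polynomials in Wigner matrices, Erd\H{o}s, Kr\"uger and Nemish \cite{EKN} obtained a bulk local law under stability assumptions, and Guionnet, Huang and Wang \cite{GHW} recently proved bulk universality. Cusps appear in the classification of singularities of the matrix Dyson equation \cite{AEK} and of free additive convolutions \cite{Mor}. Pearcey universality was proved for Wigner-type matrices by Erd\H{o}s, Kr\"uger and Schr\"oder \cite{EKS}, by adding a small Gaussian matrix and removing it again. That operation does not preserve our class of models. We know of no earlier result on eigenvalue statistics at a cusp even for general $A+UBU^*$, nor of a Tracy--Widom law for general $A^{1/2}UBU^*A^{1/2}$.

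In Theorem~\ref{thm:shape} we show that only edges and cusps occur. In Theorem~\ref{thm:loop} we characterize the Pearcey process by loop equations. Theorem~\ref{thm:main}, our main result, establishes Airy and Pearcey statistics. No stability assumption is made on the linearization of $p$.

We follow the strategy of Bourgade and Huang \cite{BH}, who characterized the sine and Airy processes by second order loop equations. Two difficulties arise at a cusp. First, the quadratic term of the Schwinger--Dyson equation vanishes in the unstable direction. The cubic term appears only after the stable directions have been eliminated, and their fluctuations cannot be neglected. We perform this elimination with a matrix-valued spectral parameter, where it becomes an algebraic identity. This is a rigorous use of replicas, suggested by Kontsevich's matrix Airy equation \cite{Kon}. Second, the resulting hierarchy is of third order. As in \cite{BH}, we turn it into a holonomic system for ratios of characteristic polynomials. We do not solve this system. Instead we show that two solutions are so close at infinity that they coincide by the Phragm\'en--Lindel\"of principle.

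The paper is organized as follows. Section 2 introduces the model, its linearization and the Schwinger--Dyson equation. The main results are stated in Section 3. Theorem~\ref{thm:shape} is proved in Section 4 and the uniqueness part of Theorem~\ref{thm:loop} in Section 5. Section 6 proves Theorem~\ref{thm:main} and completes the proof of Theorem~\ref{thm:loop}.

\begin{nremark}
We write $\tr=N^{-1}\Tr$ on $N\times N$ matrices, $\langle\cdot\rangle=\mathrm{id}\otimes\tr$ on block matrices, and $\|\cdot\|_q$ for the $L^q$ norm of a random variable or vector. For $z\in\C\setminus\R$ we put $\eta=|\im z|$. Constants $C,c>0$ do not depend on $N$, and $A\lesssim B$ means $A\le CB$. An event holds \emph{with overwhelming probability} if its complement has probability $O(N^{-D})$ for every $D$.
\end{nremark}

\section{Preliminaries}

Let $\cF=\C\langle x_1,\dots,x_n\rangle$ with $n\ge2$ and $x_j^*=x_j$.

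\begin{assumption}\label{ass}\
\begin{itemize}
\item[(a)] $p=p^*\in\cF$, and every variable occurs in $p$.
\item[(b)] $\mu_1,\dots,\mu_n$ are compactly supported atomless probability measures on $\R$, and
\begin{equation}\label{eq:div}
\int\frac{\dd\mu_j(t)}{(t-t_0)^2}=\infty\qquad\text{for all }t_0\in\supp\mu_j.
\end{equation}
\item[(c)] $D_j$ is a deterministic real diagonal $N\times N$ matrix whose spectral distribution $\mu_j^N$ converges weakly to $\mu_j$. The largest distance from an eigenvalue of $D_j$ to $\supp\mu_j$ tends to $0$.
\item[(d)] $X_j=U_jD_jU_j^*$ with independent Haar unitaries $U_j$, and $P=p(X_1,\dots,X_n)$.
\end{itemize}
\end{assumption}

Condition (b) holds for Jacobi measures on finitely many intervals with exponents in $(-1,1]$. We also write $x_1,\dots,x_n$ for free variables with laws $\mu_j$, generating a tracial von Neumann algebra $(M,\tau)$. Let $\nu$ be the law of $p(x)$ and $m(z)=\int(t-z)^{-1}\dd\nu(t)$. Replacing $\mu_j$ by $\mu_j^N$ defines $m_N^{\square}$. Finally, let $m_N(z)=\tr(P-z)^{-1}$ and $\epsilon_N=\max_jW_1(\mu_j^N,\mu_j)$, where $W_1$ is the Wasserstein distance.

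\begin{definition}
Let $\Sigma(p)$ be the set of $E\in\R$ such that $p-E$ is a product of two nonconstant polynomials, or vanishes on all of $\R^n$. A point $E\in\supp\nu\setminus\Sigma(p)$ is \emph{singular} if $\liminf_{\C_+\ni z\to E}\im m(z)=0$.
\end{definition}

Every boundary point of $\supp\nu$ outside $\Sigma(p)$ is singular. Vol\v{c}i\v{c} \cite{Vol} proved that $p-E$ is irreducible for all but finitely many $E$ unless $p$ is \emph{composite}, that is, $p=f(q)$ with $q\in\cF$ and a one-variable polynomial $f$ of degree at least two. So $\Sigma(p)$ is finite if $p$ is not composite.

\subsection{Linearization}

The first part of the next lemma is the minimal self-adjoint linearization of \cite{HMV,EKN}. For the second part we use the following facts from \cite{Cohn}: $\cF$ embeds in a skew field, and every left ideal of $\cF$ is a free module of unique rank.

\begin{lemma}\label{lem:pencil}
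There are Hermitian $k\times k$ matrices $A_0^0$ and $A_1^0,\dots,A_n^0\neq0$, and a column $V^0$ of linearly independent polynomials of degree less than $\deg p$ with $V^0_1=1$, such that $L^0(z)=A_0^0-ze_1e_1^*+\sum_jA_j^0x_j$ has the following properties.
\begin{itemize}
\item[(i)] $L^0(z)V^0=(p-z)e_1$, and the matrix $Q$ obtained by deleting the first row and column of $L^0$ is invertible over $\cF$. Hence $L^0(z)^{-1}=V^0(p-z)^{-1}V^{0*}+W^0$ with $W^0=0\oplus Q^{-1}$.
\item[(ii)] If $p-E$ is irreducible, then no subspace of $\C^k$ other than $0$ and $\C^k$ is mapped by all coefficients of $L^0(E)$ into one subspace of the same dimension.
\end{itemize}
\end{lemma}
\begin{proof}
Define linear maps on $\cF$ by $\partial_j1=0$ and $\partial_j(x_lw)=\delta_{jl}w$. Let $\widetilde S=\{a(\partial)p:a\in\cF\}$ and $S=\sum_j\partial_j\widetilde S$. Then $\widetilde S=S\oplus\C p$ and $1\in S$. Since $p=p^*$, the formula $[a(\partial)p,b(\partial)p]=((b^*a)(\partial)p)(0)$ defines a nondegenerate Hermitian form on $\widetilde S$. For this form each $\partial_j$ is symmetric, $[q,p]=q(0)$, and $S=1^\perp$.

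Choose a basis $q_1=p$, $q_2,\dots,q_k\in S$ of $\widetilde S/\C1$, and let $V^0$ be the dual basis of $S$. Put
\[
(A_j^0)_{ab}=[\partial_jq_a,q_b],\qquad (A^0_0)_{ab}=-[q_a,q_b]+[q_a,p][1,q_b]+[q_a,1][p,q_b].
\]
The $a$-th entry of $L^0(0)V^0$ is $\sum_jx_j\partial_jq_a-q_a+q_a(0)+[q_a,1]p=\delta_{a1}p$. Moreover $Q=-(1-\sum_jN_jx_j)H$, where $H$ is the invertible Gram matrix of $S/\C1$ and the $N_j$ represent the jointly nilpotent maps $\partial_j$ on this space. Schur's complement formula completes (i).

If (ii) fails, there are invertible scalar matrices with $\alpha L^0(E)\beta=\bigl(\begin{smallmatrix}L_1&0\\ *&L_2\end{smallmatrix}\bigr)$ and square blocks $L_i$ of size $l_i\ge1$. By (i), $L^0(E)$ is equivalent over $\cF$ to $(p-E)\oplus1$. So $L_1,L_2$ are invertible over the skew field, and the left module $\cF/\cF(p-E)$ has the submodule $\cF^{l_1}/\cF^{l_1}L_1$ with quotient $\cF^{l_2}/\cF^{l_2}L_2$. The preimage $\mathcal I\subset\cF$ of this submodule is free, and $\mathcal I\oplus\cF^{l_1}\cong\cF^{l_1+1}$. Thus $\mathcal I$ is principal, and irreducibility gives $\mathcal I=\cF(p-E)$ or $\mathcal I=\cF$. So $L_1$ or $L_2$ is invertible over $\cF$. In the first case, (i) shows that the first $l_1$ entries of $\beta^{-1}V^0$ lie in $\cF(p-E)$. In the second, the last $l_2$ entries of $V^{0*}\alpha^{-1}$ lie in $(p-E)\cF$. Both are impossible, since these entries are nonzero and of degree less than $\deg p$.
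\end{proof}

The subordination functions of $L^0$ may be infinite at a singular point. This already happens at a symmetric cusp of $x_1+x_2$. We therefore pass to the variables $y_j(x_j)=(\theta_j-x_j)^{-1}$. Fix $E\notin\Sigma(p)$, and call $\theta\in\R^n$ \emph{admissible} if $p(\theta)\ne E$ and $|\theta_j|>1+\max_{t\in\supp\mu_j}|t|$ for all $j$.

Write $A_j^0=B_j\eps_jB_j^*$, with $B_j$ an injective $k\times k_j$ matrix and $\eps_j$ diagonal with entries $\pm1$. Let $B=(B_1,\dots,B_n)$, $\eps=\bigoplus\eps_j$, $\Delta=\bigoplus\eps_j(x_j-\theta_j)$ and $b=B^*V^0(\theta)$. On $\C\be\oplus\bigoplus_j\C^{k_j}$ define
\begin{equation}\label{eq:L}
L(z)=\begin{pmatrix}p(\theta)-z&b^*\\ b&-\Delta^{-1}-B^*W^0(\theta)B\end{pmatrix}=K(z)+\sum_jA_jy_j(x_j).
\end{equation}
Here $A_j$ is $\eps_j$ placed in the $j$-th block, and $K(z)=K(0)-zJ$ with $J=\be\be^*$. Let $L_\theta$ be the value of $L^0(E)$ at $x=\theta$.

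\begin{lemma}\label{lem:L}
Let $V=(1,\Delta B^*V^0)$ and $W=0\oplus(\Delta B^*W^0B\Delta-\Delta)$. Then
\begin{equation}\label{eq:G}
G(z):=L(z)^{-1}=V(p-z)^{-1}V^*+W.
\end{equation}
The matrix $\eps B^*L_\theta^{-1}B$ has no nontrivial invariant subspace of the form $\mathcal U=\bigoplus_j\mathcal U_j$ with $\mathcal U_j\subset\C^{k_j}$.
\end{lemma}
\begin{proof}
From $B\Delta B^*=L^0(E)-L_\theta$ we get $b^*\Delta B^*V^0=p-p(\theta)$ and $W^0(\theta)B\Delta B^*V^0=V^0(\theta)-V^0$. Hence $L(z)V=(p-z)\be$. Woodbury's identity shows that the lower right blocks of $L$ and $W$ are inverse to each other, and \eqref{eq:G} follows.

If $\mathcal U$ is invariant, then every coefficient of $L^0(E)$ maps $L_\theta^{-1}B\mathcal U$ into $B\mathcal U$. By Lemma~\ref{lem:pencil}, $B\mathcal U$ is $0$ or $\C^k$. In the first case every $\mathcal U_j$ is $0$. In the second, $\mathcal U_j\supset\eps_jB_j^*\C^k=\C^{k_j}$.
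\end{proof}

\subsection{The Schwinger--Dyson equation}

Let $I_j\not\ni\theta_j$ be a finite union of compact intervals containing $\supp\mu_j$ in its interior. On each component, parametrized by $t=t_0+t_1\cos\vartheta$, consider the functions $\cos(l\vartheta)/(1+l^3)$, $l\ge0$. Let $\mathcal T_j$ be the Hilbert space having all of them as an orthonormal basis. It is a Sobolev algebra of Lipschitz functions containing $C^\infty(I_j)$, and the sup norms of the basis elements are summable.

Let $\cH$ be the Hilbert space of tuples $\sigma=(\sigma_j)$ of bounded matrix-valued linear maps on $\mathcal T_j$ with a common value $\sigma(1)=\sigma_j(1)$. For $\sigma\in\cH$ and $z\in\C$, let $\cD(\sigma,z)$ have the components
\begin{equation}\label{eq:D}
\begin{aligned}
\cD_j(\varphi)&=\sigma(1)A_j\sigma_j(y_j\varphi)-\sigma_j(y_j)A_j\sigma_j(\varphi)+\sigma_j(\varphi)-\sigma(1)\mu_j(\varphi),\qquad\varphi\in\mathcal T_j,\\
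\cD_0&=\sigma(1)K(z)+\sum_j\sigma_j(y_j)A_j-1.
\end{aligned}
\end{equation}
We write $\cD^N$ when $\mu_j$ is replaced by $\mu_j^N$. Evaluating $G$ at the random matrices and at the free variables, define
\[
\sigma_{N,j}(z)(\varphi)=\langle G(z)\varphi(X_j)\rangle,\qquad\sigma_j(z)(\varphi)=(\mathrm{id}\otimes\tau)(G(z)\varphi(x_j)).
\]
Then $\be^*\sigma_N(z)(1)\be=m_N(z)$, and the component $\cD^N_0(\sigma_N(z),z)$ vanishes. The other components are estimated by integration by parts on the unitary group, a method that goes back to \cite{PV}.

\begin{lemma}\label{lem:noise}
Let $z\in\C_+$ with $N^{-1}\le\eta\le1$. Put $\cD_N=\cD^N(\sigma_N(z),z)$ and $\Lambda=(1+\|\sigma_N(z)\|^2)^{1/2}$. For every integer $l\ge1$,
\begin{equation}\label{eq:noise1}
\|\cD_N/\Lambda\|_{2l}\le C_l(N\eta)^{-1}.
\end{equation}
If $T$ is a linear map with $\|T\|\lesssim1$, and $\Lambda_T$ is the norm of the $\sigma$-derivative of $T\cD^N$ at $(\sigma_N(z),z)$, then
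\begin{equation}\label{eq:noise2}
\|T\cD_N\|_{2l}^2\le C_l(N\eta)^{-2}\|(\im m_N+\eta^2)\Lambda_T\|_l.
\end{equation}
\end{lemma}
\begin{proof}
For an $N\times N$ matrix $H$, let $\partial^j_H$ be the complexified derivative along $U_j\mapsto \mathrm e^{tH}U_j$. Thus $\partial_H^j\varphi(X_j)=[H,\varphi(X_j)]$ and $\E\partial^j_HF=0$. For matrix units $E_{ab}$, a direct computation gives $\sum_{a,b}\partial^j_{E_{ab}}(G\varphi(X_j))_{ab}=-N^2\cD_{N,j}(\varphi)$. Let $\iota$ consist of an index $j$, a basis element $\varphi_\iota$ and a matrix entry, and let $\cD_\iota$ be the corresponding coordinate of $\cD_N$. Then
\[
\E[\cD_\iota F]=\E[\partial_\iota F],\qquad\partial_\iota=N^{-2}\partial^j_H,
\]
where $H$ is the corresponding $N\times N$ block of $G\varphi_\iota(X_j)$.

By \eqref{eq:G}, $\tr|G|^3\lesssim1+\im m_N/\eta^2$. So H\"older's inequality gives
\[
\|\partial_\iota\sigma_N\|+\|\partial_\iota\overline{\sigma_N}\|\lesssim\|\varphi_\iota\|_\infty(N\eta)^{-2}(\im m_N+\eta^2).
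\]
Take $F=\overline{(T^*T\cD_N)_\iota}\,\|T\cD_N\|^{2l-2}$ and sum over $\iota$. H\"older's inequality then yields \eqref{eq:noise2}.

Next take $F=\overline{\cD_\iota}\|\cD_N\|^{2l-2}\Lambda^{-2l}$. Since $\cD^N$ is quadratic and $\im m_N\lesssim\Lambda$, the variable $Z=\|\cD_N\|/\Lambda$ satisfies $\E Z^{2l}\lesssim(N\eta)^{-2}\E(Z^{2l-2}+Z^{2l-1})$. This proves \eqref{eq:noise1}.
\end{proof}

For fixed $z$, asymptotic freeness \cite{Voi} gives $\sigma_N(z)\to\sigma(z)$ in probability. Hence $\cD(\sigma(z),z)=0$ for small $\eta>0$, and for all nonreal $z$ by analyticity and the same argument in $\C_-$. Using $D_j\otimes1$ in place of $D_j$, we see likewise that the free model with laws $\mu_j^N$ solves $\cD^N=0$.

Let $\sigma$ be a solution with $g=\sigma(1)$ invertible. Put $h_j=g^{-1}\sigma_j(y_j)A_j$ and $\omega_j=h_j-g^{-1}$. Then \eqref{eq:D} says that
\begin{equation}\label{eq:sub}
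\sigma_j=R_j\mu_j,\qquad R_j(t)=(A_jy_j(t)-\omega_j)^{-1},\qquad g^{-1}=K(z)+\sum_jh_j,
\end{equation}
provided that $\sigma_j$ has a density or that $A_jy_j-\omega_j$ is invertible on $I_j$. This is matrix-valued subordination \cite{BMS}. For $\sigma(z)$, the matrix $R_j(x_j)$ is the conditional expectation of $G(z)$ onto the algebra of $x_j$. Integrating $(A_jy_j-\omega_j)R_j=1$ gives $h_jg=A_j\sigma_j(y_j)$, so $h_j$ is supported in the $j$-th diagonal block.

The function $S_j=1-g^{-1}R_j$ has mean zero, and its range lies in the $j$-th block. For two solutions of the form \eqref{eq:sub}, at $z$ and $z'$, integrating $R_j-R_j'=R_j(\omega_j-\omega_j')R_j'$ gives
\begin{equation}\label{eq:two}
h_j'-h_j=\int S_j\Bigl((z-z')J+\sum_{l\ne j}(h_l'-h_l)\Bigr)(1-R_j'g'^{-1})\,\dd\mu_j.
\end{equation}

\section{Main results}

Assumption~\ref{ass} is in force throughout. Our first result describes the limiting density.

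\begin{theorem}\label{thm:shape}
Let $E$ be a singular point. Then $m$ has a real limit $m_*$ at $E$. There are functions $\Psi$ and, for large $N$, $\Psi_N$, analytic in a fixed disc around $m_*$ and real on $\R$, such that $|\Psi_N-\Psi|\le C\epsilon_N$ and
\[
\Psi(m(z))=z=\Psi_N(m_N^\square(z))\qquad\text{for }z\in\C_+\text{ near }E.
\]
For some $\gamma>0$, one of the following holds.
\begin{itemize}
\item[(i)] (Edge) $\Psi(m_*+u)=E\pm\gamma^{-3}u^2+O(u^3)$. The density of $\nu$ vanishes on one side of $E$, and is asymptotic to $\pi^{-1}\gamma^{3/2}|t-E|^{1/2}$ on the other.
\item[(ii)] (Cusp) $\Psi(m_*+u)=E-\gamma^{-4}u^3+O(u^4)$. The density is asymptotic to $\frac{\sqrt3}{2\pi}\gamma^{4/3}|t-E|^{1/3}$.
\end{itemize}
\end{theorem}

Put $\kappa=2$ at an edge and $\kappa=3$ at a cusp. Replacing $p$ by $-p$ if necessary, we assume that the sign in (i) is $+$, so that $E$ is a right edge. Let $m_N^*$ be the zero of $\Psi_N^{(\kappa-1)}$ near $m_*$, and set
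\[
E_N=\Psi_N(m_N^*),\qquad\alpha_N=\gamma^2N^{1/2}\Psi_N'(m_N^*).
\]
At an edge, $E_N$ is the nearby edge of the free model with laws $\mu_j^N$. At a cusp, that model has a small gap if $\alpha_N>0$ and a small positive minimum if $\alpha_N<0$.

The Airy process is the limit of the GUE at its right edge \cite{TW1}. The Pearcey process with parameter $\alpha$ is the determinantal process with kernel
\[
K_\alpha(x,y)=\frac1{(2\pi\ii)^2}\int_\Xi\dd z\int_{-\ii\infty}^{\ii\infty}\dd w\,\frac{\exp(-w^4/4+\alpha w^2/2-yw+z^4/4-\alpha z^2/2+xz)}{w-z},
\]
where $\Xi$ consists of the rays from $\pm\infty\mathrm e^{\ii\pi/4}$ to $0$ and from $0$ to $\pm\infty\mathrm e^{-\ii\pi/4}$.

For the second result, let $s$ be a random Nevanlinna function, extended by $s(\bar w)=\overline{s(w)}$, such that $s(\ii)$ has all moments. Given $w_0,\dots,w_r\in\C\setminus\R$, write $s_i=s(w_i)$ and $\partial_i=\partial/\partial w_i$, and let $s[i,l,\dots]$ be the divided difference of $s$ at $w_i,w_l,\dots$. Let $F=s_1\cdots s_r$, and let $F_i$ and $F_{il}$ be this product with the indicated factors removed. The \emph{edge hierarchy} consists of the equations
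\begin{equation}\label{eq:Ai}
\E\Bigl[(s_0^2-w_0)F+\sum_{i=1}^r\partial_is[0,i]\,F_i\Bigr]=0
\end{equation}
for all $r\ge0$ and all $w_0,\dots,w_r$. The \emph{cusp hierarchy} with parameter $\alpha\in\R$ consists of
\begin{equation}\label{eq:Pe}
\E\Bigl[\bigl(s_0^3-\alpha s_0+w_0+s[0,0,0]\bigr)F+\sum_{i=1}^r\partial_i\bigl(s[0,i](2s_0+s_i)\bigr)F_i+\sum_{1\le i\ne l\le r}\partial_i\partial_ls[0,i,l]\,F_{il}\Bigr]=0.
\end{equation}

\begin{theorem}\label{thm:loop}
Each hierarchy has exactly one solution in law. The measure in the Nevanlinna representation of $s$ is the Airy process for \eqref{eq:Ai}, and the Pearcey process with parameter $\alpha$ for \eqref{eq:Pe}.
\end{theorem}

The characterization of the Airy process is due to Bourgade and Huang \cite{BH}. Our proof treats both cases together. We now state the main result.

\begin{theorem}\label{thm:main}
Let $E$ be a singular point, let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $P$, and let
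\[
\mathcal X_N=\sum_{i=1}^N\delta_{\gamma N^{\kappa/(\kappa+1)}(\lambda_i-E_N)}.
\]
\begin{itemize}
\item[(i)] At an edge, $\mathcal X_N$ converges to the Airy process. For every sufficiently small $\epsilon>0$, the largest eigenvalue $\lambda$ below $E+\epsilon$ satisfies $\gamma N^{2/3}(\lambda-E_N)\Rightarrow\mathrm{TW}_2$. If $E=\max\supp\nu$, the same holds for the largest eigenvalue of $P$.
\item[(ii)] At a cusp, if $\alpha_N\to\alpha\in\R$, then $\mathcal X_N$ converges to the Pearcey process with parameter $\alpha$.
\end{itemize}
The point processes converge in law, and all their correlation measures converge vaguely.
\end{theorem}

\begin{remark}\
\begin{itemize}
\item If $\epsilon_N=o(N^{-\kappa/(\kappa+1)})$, as when the entries of $D_j$ are quantiles of $\mu_j$, then $E_N$ may be replaced by $E$, and $\alpha=0$. By conditioning on eigenvalues, any of the $X_j$ may be taken to be a GUE matrix.
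\item If $p=f(q)$ is composite, the eigenvalues of $P$ are the images under $f$ of those of $q(X)$. Distant parts of the spectrum of $q(X)$ may then be superposed.
\item We do not treat orthogonal conjugation or the energies in $\Sigma(p)$, and we obtain no rate of convergence.
\end{itemize}
\end{remark}

\begin{corollary}
Let $A$ and $B$ be positive diagonal matrices satisfying Assumption~\ref{ass}(c), whose limits are supported in $(0,\infty)$ and satisfy Assumption~\ref{ass}(b). This includes the Jacobi measures of \cite[Theorem 3.3]{Ji}. Then both extreme eigenvalues of $A^{1/2}UBU^*A^{1/2}$ have Tracy--Widom fluctuations, and Theorem~\ref{thm:main} applies at every interior edge and every cusp of the free multiplicative convolution.
\end{corollary}
\begin{proof}
Take $p=x_1x_2x_1$, $D_1=A^{1/2}$ and $D_2=B$. Condition \eqref{eq:div} is preserved by the square root. In a factorization of $p-E$, one factor is a multiple of $x_1-t$. Setting $x_1=t$ gives $t^2x_2=E$, so $E=0$. Thus $\Sigma(p)=\{0\}$, which does not meet $\supp\nu$.
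\end{proof}

\section{Proof of Theorem \ref{thm:shape}}

Fix a singular point $E$. We first show that the subordination functions stay bounded and away from the supports, which is the analogue of the stability bound in \cite{Ji}. We then show that the linearized equation has exactly one unstable direction.

\subsection{Stability bounds}

Let $\Pi_j$ be the projection of $L^2(M)$ onto the closed span of the alternating products of centered functions of the variables that begin with a function of $x_j$. These projections are mutually orthogonal, and
\begin{equation}\label{eq:Pi}
(1-\Pi_j)\varphi(x_j)(1-\Pi_j)=\mu_j(\varphi)(1-\Pi_j).
\end{equation}
Let $\mathcal A$ be the unital $C^*$-algebra generated by all $x_j$ and $\Pi_j$.

\begin{lemma}\label{lem:ann}
Let $\xi\ne0$ be a vector in a representation $H$ of $\mathcal A$ with $(p-E)\xi=0$. If $q\in\cF$, $\deg q\le\deg p$ and $q\xi=0$, then $q\in\C(p-E)$.
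\end{lemma}
\begin{proof}
Let $F\subset H$ be finite-dimensional and $F'=F+\sum_jx_jF$. We claim that
\begin{equation}\label{eq:iso}
\dim F'\ge n\dim F.
\end{equation}
Fix $j$ and put $H_0=(1-\Pi_j)H$. By \eqref{eq:Pi}, $\varphi\otimes h\mapsto\varphi(x_j)h$ is an isometry of $L^2(\mu_j)\otimes H_0$ into $H$. Its adjoint, restricted to $F'$, is a family of maps $e(t):F'\to H_0$ with
\[
\int\|e(t)v\|^2\dd\mu_j\le\|v\|^2,\qquad e:=\int e(t)\,\dd\mu_j=(1-\Pi_j)|_{F'}.
\]
For almost every $t$, the map $e(t)$ kills $(x_j-t)F$. This space has dimension $\dim F$ for all but finitely many $t$. Since $\mu_j$ is atomless, the projection $\pi(t)$ onto $\ran e(t)$ has rank at most $\dim F'-\dim F$ almost everywhere. By Cauchy--Schwarz, $ee^*\le\int\pi(t)\dd\mu_j$. Taking traces shows that the compression of $\Pi_j$ to $F'$ has trace at least $\dim F$. Summing over $j$ proves \eqref{eq:iso}.

Let $\cF_l$ be the polynomials of degree at most $l$, and let $\mathcal N_l\subset\cF_l$ consist of those that kill $\xi$. Since $\dim\cF_l=1+n\dim\cF_{l-1}$, \eqref{eq:iso} with $F=\cF_{l-1}\xi$ gives $\dim\mathcal N_l\le1+n\dim\mathcal N_{l-1}$. Let $q_0$ be a nonzero polynomial of least degree $l_0\ge1$ that kills $\xi$. By induction $\dim\mathcal N_{l_0+i}\le\dim\cF_i$, so $\mathcal N_{l_0+i}=\cF_iq_0$. Hence $q_0$ is a right factor of $p-E$, and the lemma follows from irreducibility.
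\end{proof}

\begin{proposition}\label{prop:bound}
There are an admissible $\theta$ and points $z_i\to E$ in $\C_+$ with $\im z_i\ll\im m(z_i)\ll1$, such that $g(z_i)$ and $h_j(z_i)$ converge. In the limit $g$ is invertible, and $A_jy_j(t)-\omega_j$ is invertible for all $t\in\supp\mu_j$.
\end{proposition}
\begin{proof}
At $\nu$-almost every $t$ we have $\limsup_{\eta\to0}\im m(t+\ii\eta)>0$. So every half-disc around $E$ contains points with $\im m>\eta^{1/2}$. By connectedness, it either contains a point with $\im m=\eta^{1/2}$, or $\im m>\eta^{1/2}$ throughout. As $E$ is singular, in both cases we find $z_i$ as required. We pass to subsequences freely.

The vectors $(p-z_i)^{-1}\in L^2(M)$ have squared norm $\im m(z_i)/\im z_i\to\infty$. After normalization they define states on $\mathcal A$, which converge to a state whose cyclic vector is killed by $p-E$. By Lemma~\ref{lem:ann}, the seminorms
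\[
|q|_i^2=\tau\bigl(q\,\im(p-z_i)^{-1}q^*\bigr)/\im m(z_i)
\]
on $\cF_{\deg p}$ converge to a seminorm with kernel $\C(p-E)$.

\emph{Step 1: bounds for any admissible $\theta$.} The entries of $\Delta B^*V^0$ are linearly independent and vanish at $\theta$, whereas $p(\theta)\ne E$. So for large $i$ the lower right block $g'$ of $g=g(z_i)$ has positive definite imaginary part. Applying $\cD_0=0$ to $\be$ gives
\begin{equation}\label{eq:first}
g\begin{pmatrix}p(\theta)-z\\ b\end{pmatrix}=\be.
\end{equation}
Hence $g$ is invertible, and \eqref{eq:sub} holds.

For a vector $w$ put $v=R_j(t)^*w$, and let $v_j$ be its $j$-th block. Consider the polynomial
\[
q=v^*(A_jy_j(x_j)-\omega_j)V=w^*V+\frac{x_j-t}{t-\theta_j}\,v_j^*B_j^*V^0.
\]
The conditional expectation of $\im G$ onto the algebra of $x_j$ is $\im R_j=R_j(\im\omega_j)R_j^*$. Therefore
\begin{equation}\label{eq:gram}
\im m(z_i)\,|q|_i^2=v^*(\im\omega_j)v=w^*\im R_j(t)\,w.
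\end{equation}
In particular $\im\omega_j\ge0$. The polynomial $p-E$ is irreducible and involves two variables, so it is not of the form $(x_j-t)q'$. By compactness, $|v_j|\lesssim|q|_i+|w|$ uniformly in $t\in\supp\mu_j$ and large $i$. Integrating \eqref{eq:gram} and using $\|\im g\|\lesssim\im m$, we obtain
\begin{equation}\label{eq:L2}
\int\|R_j(t)A_j\|^2\dd\mu_j(t)\le C.
\end{equation}
Thus $gA_j$ is bounded for every $j$, and $g$ is bounded by \eqref{eq:first}.

The $j$-th diagonal block of $R_j$ is $(\eps_jy_j-\wh\omega_j)^{-1}$, where $\wh\omega_j=h_j-g_{jj}^{-1}$. By \eqref{eq:L2}, each eigenvalue $\lambda$ of $\wh\omega_j\eps_j$ satisfies $\int|y_j-\lambda|^{-2}\dd\mu_j\le C$. By \eqref{eq:div} and Fatou's lemma, these eigenvalues stay away from $y_j(\supp\mu_j)$.

\emph{Step 2: choice of $\theta$.} Let $\rho_j(x_j)$ be the conditional expectation of $B_j^*L^0(z_i)^{-1}B_j$ onto the algebra of $x_j$. It does not depend on $\theta$. From \eqref{eq:G} and Step 1,
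\[
\rho_j(t)=\bigl(1-(\theta_j-t)\wh\omega_j\eps_j\bigr)^{-1}\wh\omega_j.
\]
So $\rho_j$ is rational of bounded degree and $\wh\omega_j=\rho_j(\theta_j)$. Its poles are the points $\theta_j-1/\lambda$ for the nonzero eigenvalues $\lambda$ of $\wh\omega_j\eps_j$. By Step 1 for one fixed $\theta$, the functions $\rho_j$ are bounded in $L^2(\mu_j)$, and their poles stay away from $\supp\mu_j$. Normalize the denominators. The numerators are then bounded in $L^2(\mu_j)$, hence have bounded coefficients. So the poles converge in $\C\cup\{\infty\}$, and $\rho_j$ converges locally uniformly off the finite set $\mathcal Z_j$ of their finite limits.

Choose an admissible $\theta$ such that $\theta_j\notin\mathcal Z_j$ and
\[
\int\frac{\theta_j-t}{t-t_*}\,\dd\mu_j(t)\ne0\qquad\text{for all }t_*\in\mathcal Z_j.
\]
This excludes finitely many values of each $\theta_j$. Then $\wh\omega_j$ converges. In the limit, the eigenvalues of $\eps_jg_{jj}$ are the numbers $\int(y_j-\lambda)^{-1}\dd\mu_j$, where $\lambda=0$ or $\lambda=(\theta_j-t_*)^{-1}$. None of them is zero. Hence $g_{jj}^{-1}$, $h_j$ and $g^{-1}=K+\sum h_j$ are bounded. The last assertion follows from
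\[
\det(A_jy_j-\omega_j)=\det g^{-1}\det g_{jj}\det(\eps_jy_j-\wh\omega_j).\qedhere
\]
\end{proof}

Fix this $\theta$, and choose $I_j$ so small that the limit of $A_jy_j-\omega_j$ is invertible on $I_j$. Then $\sigma(z_i)$ converges in $\cH$ to a solution $\sigma_*$ at $z=E$. It is Hermitian because $\im m(z_i)\to0$. We put $m_*=\be^*\sigma_*(1)\be$.

\subsection{The unstable direction}

In this subsection $g,h_j,R_j,S_j$ refer to $\sigma_*$. Let $\cL$ be the derivative of $\cD$ at $(\sigma_*,E)$. It acts on $\bv=(\delta,\zeta)\in\cH\oplus\C$. Let $u(\bv)=\be^*\delta(1)\be$.

For tuples $Z=(Z_j)$ with $Z_j$ in the $j$-th diagonal block, write $Z^{(j)}=\sum_{l\ne j}Z_l$ and define
\[
(\cB Z)_j=\int S_jZ^{(j)}S_j^*\,\dd\mu_j,\qquad\beta_j=\int S_jJS_j^*\,\dd\mu_j.
\]

\begin{proposition}\label{prop:PF}
The fixed space of $\cB$ is spanned by one tuple $Y$, with every $Y_j$ positive definite on $\C^{k_j}$. The fixed space of the dual map is spanned by a functional that does not vanish at $\beta$. The operator $\cL$ has closed range, and its kernel is spanned by a vector $\bv_1=(\Phi,0)$ with $u(\bv_1)=1$.
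\end{proposition}
\begin{proof}
Apply \eqref{eq:two} to $\sigma(z_i)$ and its adjoint, and use $\im\omega_j\ge0$. This shows that $-\im h_j(z_i)\ge0$. Also $\eta J-\sum_j\im h_j=g^{-1}(\im g)g^{*-1}$ at $z_i$. Dividing by $\im m(z_i)$ and passing to the limit, we obtain $Y\ge0$ with
\begin{equation}\label{eq:Y}
\cB Y=Y,\qquad \be^*g\Bigl(\sum_jY_j\Bigr)g\be=1.
\end{equation}

We claim that every nonzero fixed point $Y'\ge0$ is positive definite. Put $\mathcal U_j=\ran Y_j'$, $\mathcal U=\bigoplus\mathcal U_j$ and $\mathcal U^{(j)}=\bigoplus_{l\ne j}\mathcal U_l$. Let
\[
C(t)=(1-S_j(t))^{-1}=1+(A_jy_j(t)-h_j)g,\qquad t\in\supp\mu_j.
\]
The space $\mathcal U_j$ is spanned by the vectors $S_j(t)v$ with $v\in\mathcal U^{(j)}$. Since $\int C^{-1}\dd\mu_j=1$, the vectors $C(t)^{-1}v$ span $\mathcal U$. Now
\[
S_j(t')-S_j(t)=(y_j(t')-y_j(t))\,C(t')^{-1}A_jg\,C(t)^{-1},
\]
and $\supp\mu_j$ has no isolated points. So $C(t')^{-1}A_jg\,\mathcal U\subset\mathcal U_j$ for all $t'$. Averaging over $t'$ gives $A_jg\,\mathcal U\subset\mathcal U_j$. It follows that
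\[
C(t')C(t)^{-1}v=v+(y_j(t')-y_j(t))A_jg\,C(t)^{-1}v\in\mathcal U,
\]
and hence $h_jg\,\mathcal U\subset\mathcal U$.

The lower right block of $g$ is $g'=(\bigoplus h_j-B^*L_\theta^{-1}B)^{-1}$. The two inclusions give $g'\mathcal U=\eps\mathcal U$ and $B^*L_\theta^{-1}B\,\eps\mathcal U\subset\mathcal U$. Lemma~\ref{lem:L}, applied to $\eps\mathcal U$, proves the claim.

If $Z$ is a nonzero Hermitian fixed point, then $Y-cZ$ is positive semidefinite and singular for some real $c$. By the claim it is zero. So the fixed space is $\C Y$.

Let $\chi(Z)=\sum_j\Tr(Y^{(j)}gZ_jg)$. The matrix $gS_j=g-R_j$ is Hermitian, so for every $\Omega$,
\[
\Tr\Bigl(Y^{(j)}g\int S_j\Omega S_j^*\,\dd\mu_j\,g\Bigr)=\Tr(gY_jg\,\Omega).
\]
Therefore $\chi\circ\cB=\chi$, and $\chi(\beta)=1$ by \eqref{eq:Y}.

On $\delta_j$, the operator $\cL$ is multiplication by the invertible smooth function $g(A_jy_j-\omega_j)$, up to finite rank. So it has closed range. Suppose that $\cL(\delta,\zeta)=0$. Put
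\[
\Omega_j=g^{-1}\bigl(\delta_j(y_j)A_j-\delta(1)\omega_j\bigr),\qquad Z_j=g^{-1}\delta(1)g^{-1}-\Omega_j.
\]
The components $j\ge1$ of the equation give $\delta_j=R_j\Omega_jR_j\,\mu_j$. Evaluating at $1$ gives $Z_j=\int S_j\Omega_jS_j^*\dd\mu_j$. The component $0$, together with $\sum_j\omega_j=-K-(n-1)g^{-1}$, gives $\Omega_j=\zeta J+Z^{(j)}$. Thus $Z=\cB Z+\zeta\beta$. Applying $\chi$ shows that $\zeta=0$, so $Z\in\C Y$. Conversely, $Z=Y$ yields a kernel element, and it has $u=1$ by \eqref{eq:Y}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:shape}}

By Proposition~\ref{prop:PF}, there is a bounded operator $\cM$ with values in $\ker u$ such that $\bv=u(\bv)\bv_1+\cM\cL\bv$ for all $\bv$. For small $u\in\C$, the equation
\[
\bv=u\bv_1+\cM\bigl(\cL\bv-\cD((\sigma_*,E)+\bv)\bigr)
\]
has a unique small solution $\bv(u)$ by the contraction principle. It is analytic in $u$. Define $\Psi(m_*+u)$ as $E$ plus its $\zeta$-component. Using $\cD^N$ instead defines $\bv^N(u)$ and $\Psi_N$, which differ from $\bv(u)$ and $\Psi$ by $O(\epsilon_N)$. Every small $\bv$ satisfies
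\begin{equation}\label{eq:near}
\|\bv-\bv(u(\bv))\|\lesssim\|\cD((\sigma_*,E)+\bv)\|.
\end{equation}

In particular, the curve $(\sigma_*,E)+\bv(u)$ contains $(\sigma(z),z)$ and its adjoint for $z$ near $z_i$, if $i$ is large. By analytic continuation, the whole curve solves $\cD=0$, and $u\mapsto\bar u$ acts on it by taking adjoints. The same holds for $\bv^N$, because the free model depends continuously on the laws.

The function $\Psi$ is not constant, and $\Psi'(m_*)=0$ because $\bv'(0)=\bv_1$. So $\Psi(m_*+u)=E+cu^\kappa+O(u^{\kappa+1})$ with $c\ne0$ and $\kappa\ge2$. By \eqref{eq:near}, there is $r_0>0$ such that for $z$ near $E$,
\begin{equation}\label{eq:holder}
\|\sigma-\sigma_*\|\le r_0\quad\Longrightarrow\quad\|\sigma-\sigma_*\|\lesssim\bigl(|z-E|+\epsilon_N+\|\cD^N(\sigma,z)\|\bigr)^{1/\kappa}.
\end{equation}
The same holds for $\cD$ without the term $\epsilon_N$. By continuity in $z$, both free models therefore remain on their curves throughout a fixed half-disc around $E$, and $\sigma(z)\to\sigma_*$ as $z\to E$.

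It remains to determine $\kappa$. Let $\cB_u$ and $\beta_u$ be defined like $\cB$ and $\beta$, from the solution with parameter $u$. We claim that $\cB_u$ has spectral radius less than $1$ whenever $u$ is small and $\im u\cdot\im\Psi(m_*+u)>0$. The tuple $Y(u)=(-\im h_j(u)/\im u)_j$ tends to $Y$, so it is positive definite. By \eqref{eq:two},
\[
Y(u)=\cB_uY(u)+\frac{\im\Psi(m_*+u)}{\im u}\,\beta_u.
\]
Hence the spectral radius is at most $1$. If it equals $1$, then $\cB_u$ has a positive invariant functional, which must vanish at $\beta_u$. If this happened along a sequence $u\to0$, a normalized limit would contradict Proposition~\ref{prop:PF}. The claim follows.

Suppose that small $u,u'\in\C_+$ have the same image $z\in\C_+$. By \eqref{eq:two}, the tuple $(h_j(u')-h_j(u))_j$ is fixed by the off-diagonal block of a completely positive map whose diagonal blocks are $\cB_u$ and $\cB_{\bar u'}$. By Cauchy--Schwarz, this block has spectral radius less than $1$. So the two solutions coincide and $u=u'$. Consequently $cu^\kappa=\ii$ has at most one root in $\C_+$. This forces $\kappa=2$, or $\kappa=3$ and $c<0$. The asymptotics of the density follow by Stieltjes inversion. \qed

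\section{Uniqueness in Theorem \ref{thm:loop}}\label{sec:unique}

Let $\cP(s)=s^2$ if $\kappa=2$, and $\cP(s)=\alpha s-s^3$ if $\kappa=3$. Let $s$ be a solution of the corresponding hierarchy. Fix a small $\epsilon>0$ and a large $R_0$, and put $\Gamma=\{w:|w|\ge R_0,\ |\im w|\ge\epsilon|w|\}$. For $w\in\Gamma$, the equation $\cP(s)=w$ has exactly one root $s_*(w)$ in the half-plane containing $w$. The other roots are at distance at least $c|w|^{1/\kappa}$ from that half-plane.

The next lemma and the observable \eqref{eq:Z} are adapted from \cite{BH}.

\begin{lemma}\label{lem:tail}
For $w\in\Gamma$ and $l\ge2$, we have $\|s(w)-s_*(w)\|_{2l}\le C\sqrt l/|w|$, with $C$ independent of $l$ and $w$.
\end{lemma}
\begin{proof}
Put $D=\cP(s(w))-w$, $x=|D/w|$ and $h=l|w|^{-2-2/\kappa}$. Apply the hierarchy with $w_0=w$ to $F=\bar D^{\,l}D^{l-1}$, which is a polynomial in $s(w)$ and $s(\bar w)$. A divided difference at $i\ge2$ points of $\{w,\bar w\}$ is at most $|\im s(w)|/|\im w|^{i-1}$, and $|s(w)|\lesssim|w|^{1/\kappa}(1+x)^{1/\kappa}$. This gives
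\[
\E x^{2l}\le C\,\E\Bigl[h\,x^{2l-2}(1+x)^{2-2/\kappa}+\mathbf 1_{\kappa=3}\,h^2x^{2l-3}(1+x)^{5/3}\Bigr].
\]
By H\"older's inequality, $\|x\|_{2l}\lesssim h^{1/2}+h^{\kappa/2}$. Since $s(w)$ lies in the closed half-plane containing $w$, we have $|s-s_*|\lesssim|w|^{1/\kappa}\min(x,x^{1/\kappa})$. The lemma follows.
\end{proof}

On a compact subset of $\C\setminus\R$ we have $|s|\le C|s(\ii R_0)|$. So $s$ has Gaussian tails, uniformly on compact sets, and its law is determined by its moments.

Fix $r\ge1$, and put $c_i=1$ and $c_{r+i}=-1$ for $1\le i\le r$. For points $y_1,\dots,y_{2r}$ such that $y_i$ and $y_{r+i}$ lie in the same prescribed half-plane, define
\begin{equation}\label{eq:Z}
Z(y)=\E F,\qquad F=\exp\Bigl(-\sum_{i=1}^r\int_{y_{r+i}}^{y_i}s(w)\,\dd w\Bigr).
\end{equation}
The function $Z$ is analytic. On the diagonal $y_i=y_{r+i}$ it equals $1$, and there $\partial_1\cdots\partial_rZ=(-1)^r\E s(y_1)\cdots s(y_r)$. It therefore suffices to show that $Z$ is the same for all solutions.

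\begin{lemma}\label{lem:pde}
There are rational functions $q_{i\beta}$, independent of the solution $s$, regular where the $y_l$ are distinct and homogeneous of degree $|\beta|-\kappa$, such that
\begin{equation}\label{eq:pde}
\bigl(\cP(-c_i\partial_i)-y_i\bigr)Z=\sum_{|\beta|<\kappa}q_{i\beta}(y)\,\partial^\beta Z,\qquad1\le i\le2r.
\end{equation}
\end{lemma}
\begin{proof}
Expand the exponential and integrate the hierarchy in the variables $w_1,w_2,\dots$. Let the index $0$ refer to $w_0$ and an index $l\ge1$ to $y_l$. We obtain $\E[(f_\kappa-w_0)F]=0$, where
\[
f_2=s_0^2-\sum_lc_ls[0,l],\qquad
f_3=\cP(s_0)-s[0,0,0]+\sum_lc_ls[0,l](2s_0+s_l)-\sum_{l,l'}c_lc_{l'}s[0,l,l'].
\]
Now put $w_0=y_i$ and use
\[
\partial_iF=-c_is_iF,\qquad\partial_i^2F=(s_i^2-c_is_i')F,\qquad\partial_i^3F=-c_i(s_i^3-3c_is_is_i'+s_i'')F.
\]
The terms of $f_\kappa F$ that involve only the index $i$ add up to $\cP(-c_i\partial_i)F$. For $\kappa=2$, the other terms are linear in the values $s_l$, so they are first derivatives of $F$.

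For $\kappa=3$, the terms of $f_3$ involving exactly one other index $l$ add up to
\[
\frac{2c_l(s_i^2-c_is_i')-c_ls_is_l-c_l(s_l^2-c_ls_l')}{y_i-y_l}+(2c_ic_l-1)\frac{s_i-s_l}{(y_i-y_l)^2}.
\]
Those involving two other indices are linear in the values of $s$, with coefficients of degree $-2$. After multiplication by $F$, all these terms are derivatives of $F$ of order at most two.
\end{proof}

\begin{proof}[Proof of uniqueness]
Put $\varrho=1+1/\kappa$. Choose distinct points $\xi_1,\dots,\xi_{2r}$ in the prescribed half-planes, with arguments within $1/100$ of $\pm\pi/2$. For a solution $Z$ of \eqref{eq:pde} and $R>0$, let
\[
\mathbf Z(R)=\bigl(R^{-|\beta|/\kappa}(\partial^\beta Z)(R\xi)\bigr)_{\beta\in\{0,\dots,\kappa-1\}^{2r}}.
\]
Differentiate \eqref{eq:pde} and argue by induction on $|\beta|$. This expresses every $R^{-|\beta|/\kappa}(\partial^\beta Z)(R\xi)$ linearly through $\mathbf Z(R)$. As $R\to\infty$, the coefficients converge to those given by the relations $\pm(-c_i\partial_i)^\kappa=\xi_i$, where $\pm$ is the leading sign of $\cP$. In the variable $T=R^\varrho/\varrho$ we thus obtain a linear system
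\[
\frac{\dd\mathbf Z}{\dd T}=(\mathbf A+o(1))\mathbf Z.
\]
The eigenvalues of $\mathbf A$ are the sums $-\sum_ic_i\xi_i\varsigma_i$, where $\varsigma_i$ runs over the roots of $\pm\varsigma^\kappa=\xi_i$. For generic $\xi$ their real parts are distinct. By Perron's theorem on asymptotically constant systems \cite[Chapter IV]{Cop}, there is a basis of solutions for which $T^{-1}\log|\mathbf Z|$ converges to these real parts. Let $\lambda_*$ be the eigenvalue obtained by taking each $\varsigma_i$ in the half-plane of $\xi_i$, and put
\[
Z_*(y)=\exp\Bigl(-\sum_{i=1}^r\int_{y_{r+i}}^{y_i}s_*(w)\,\dd w\Bigr).
\]
Then $\log|Z_*(R\xi)|=T\re\lambda_*+o(T)$.

Let $Z$ and $Z'$ come from two solutions of the hierarchy. Consider large complex $R$ in the sector $|\arg R|\le4\pi/9$. By Lemma~\ref{lem:tail}, $|Z|+|Z'|\lesssim|Z_*|$ near $R\xi$. Cauchy's estimate on polydiscs of radius $|R|^{-1/\kappa}$ shows that $\mathbf Z/Z_*(R\xi)$ and $\mathbf Z'/Z_*(R\xi)$ are bounded in this sector. In particular, both vectors have exponent at most $\re\lambda_*$ on the positive axis.

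Only one basis solution has exponent exactly $\re\lambda_*$. So there is a nontrivial combination $D=c'Z+c''Z'$ such that
\[
|\mathbf D(R)/Z_*(R\xi)|\lesssim\exp(-cR^\varrho)\qquad\text{for large }R>0.
\]
The function $\mathbf D/Z_*(R\xi)$ is bounded and analytic in a sector of opening $8\pi/9>\pi/\varrho$. Map this sector onto a half-plane by a power function. We obtain a bounded analytic function that decays faster than every exponential along the real axis. By the Phragm\'en--Lindel\"of principle it is zero.

Hence all derivatives of $D$ vanish at $R\xi$, and $D\equiv0$. Evaluating on the diagonal gives $c'=-c''$, so $Z=Z'$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Put $a=N^{-1/(\kappa+1)}$. Let $(\sigma_N^*,E_N)$ be the point of the $N$-th curve of Section 4.3 with $\be^*\sigma_N^*(1)\be=m_N^*$. It is Hermitian. Define
\[
z(w)=E_N+\frac{a^\kappa w}{\gamma},\qquad s_N(w)=\frac{m_N(z(w))-m_N^*}{\gamma a}.
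\]
Then $s_N$ is a Nevanlinna function whose representing measure is $\mathcal X_N$.

From now on $\bv=(\sigma-\sigma_N^*,z-E_N)$. We have $\cD^N=\cL_N\bv+\cQ(\bv,\bv)$, with $\cQ$ the bilinear part of \eqref{eq:D}. The map $\bv\mapsto(u(\bv),\cL_N\bv)$ is bounded below uniformly in large $N$. So there are uniformly bounded operators $\cM_N$ such that, with $\bv_1^N$ the tangent to the curve,
\begin{equation}\label{eq:elim}
\bv=u(\bv)\bv_1^N-\cM_N\cQ(\bv,\bv)+\cM_N\cD^N.
\end{equation}
This identity holds for every $\bv$. For small $\bv$ it implies
\begin{equation}\label{eq:lin}
\|\bv\|\lesssim|u(\bv)|+\|\cD^N\|.
\end{equation}

\subsection{A weak local law}

\begin{lemma}\label{lem:weak}
There is $\eta_0>0$ such that, uniformly for $|\re z-E|\le\eta_0$ and $N^{-4/5}\le\im z\le\eta_0$, with overwhelming probability
\[
\|\sigma_N(z)-\sigma_*\|\lesssim\bigl(|z-E|+\epsilon_N+N^{-1/10}\bigr)^{1/\kappa}.
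\]
\end{lemma}
\begin{proof}
Take $\eta_0$ so small that, in this region, $\|\sigma(z)-\sigma_*\|$ and the asserted bound are both below $r_0/4$ for large $N$. At $\im z=\eta_0$, the variable $\|\sigma_N(z)-\sigma(z)\|$ tends to zero in mean. It is $CN^{-1/2}$-Lipschitz in the unitaries for the Hilbert--Schmidt metric. By concentration \cite{MM}, $\|\sigma_N(z)-\sigma_*\|\le r_0/2$ with overwhelming probability.

We have $\|\partial_z\sigma_N\|\lesssim\im m_N/\eta$, and $\eta\im m_N$ increases with $\eta$. So lowering $\eta$ by a fixed factor close to $1$ keeps $\sigma_N$ within distance $r_0$ of $\sigma_*$. At the new point, \eqref{eq:noise1} gives $\|\cD_N\|\le N^{-1/10}$ with overwhelming probability. Then \eqref{eq:holder} gives the asserted bound, and in particular restores the bound $r_0/2$. We reach any $z$ in the region in $O(\log N)$ steps.
\end{proof}

Fix $w_0,\dots,w_r\in\C\setminus\R$, put $z_i=z(w_i)$, and let
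\[
\mathsf M=1+a^{-1}\max_i\|\sigma_N(z_i)-\sigma_N^*\|.
\]
We always have $\mathsf M\le N^C$. By Lemma~\ref{lem:weak}, $a\mathsf M=o(1)$ with overwhelming probability. Since $(N\im z_i)^{-1}$ is of order $a$, \eqref{eq:lin} and \eqref{eq:noise1} give, for every $q$,
\begin{equation}\label{eq:M}
\E\mathsf M^q\lesssim1+\max_i\E|s_N(w_i)|^q.
\end{equation}

\subsection{The loop equations}

\begin{proposition}\label{prop:loop}
At a cusp, assume that $\alpha_N\to\alpha$. Then $s_N$ satisfies \eqref{eq:Ai} or \eqref{eq:Pe} up to an error $o(1)\,\E\mathsf M^{\kappa+r}$.
\end{proposition}
\begin{proof}
\emph{Step 1: replicas.} Let $d_0,\dots,d_r$ be positive integers. Let $\mathfrak F$ be a disjoint union of blocks of these sizes. One element of the $i$-th block is marked and named $i$, and $z_f=z_i$ for all $f$ in that block. For each $f\in\mathfrak F$, introduce a column $\chi_f$ and a row $\chi_f^\sharp$ of commuting indeterminates, of the same size as the random matrix $G$. Let $\G$ be the linear functional on polynomials in these indeterminates given by Wick's rule, with the only pairing
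\[
\G[\chi_f\chi_{f'}^\sharp]=\delta_{ff'}G(z_f).
\]
Put $\mathsf D=\prod_f\det L(z_f)^{-1}$. For a polynomial $\Theta$ and any derivative $\partial$ with respect to the $U_j$ or the $z_f$, we have the Gaussian identities
\begin{equation}\label{eq:wick}
\G\bigl[\chi_f^\sharp L(z_f)\,\Theta\bigr]=\G\Bigl[\frac{\partial\Theta}{\partial\chi_f}\Bigr],\qquad
\partial\bigl(\mathsf D\,\G[\Theta]\bigr)=\mathsf D\,\G\Bigl[\partial\Theta-\Theta\sum_f\chi_f^\sharp\,\partial L(z_f)\,\chi_f\Bigr].
\end{equation}

Define $\mathfrak F\times\mathfrak F$ matrices
\[
\wh\sigma_j(\varphi)_{ff'}=\langle\chi_f\chi_{f'}^\sharp\varphi(X_j)\rangle,\qquad\wh z=\mathrm{diag}(z_f),\qquad\wh\bv=(\wh\sigma-\sigma_N^*,\wh z-E_N).
\]
Let $\wh\cD$ be $\cD^N(\wh\sigma,\wh z)$, with the factors in the order written in \eqref{eq:D}. A \emph{letter} is a matrix $\lambda(\wh\bv)$, where $\lambda$ is a linear functional of norm $O(1)$. One example is $\wh u=u(\wh\bv)$. We put $\wh F=\wh u_{11}\cdots\wh u_{rr}$.

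Consider a product of $q$ entries of letters, in which each index is either marked or summed over $\mathfrak F$. By Wick's rule, its $\G$-value is a polynomial in $d=(d_0,\dots,d_r)$ of bounded degree. Let $\G_0$ be its value at $d=0$. Wick's expansion is a sum over permutations of the $q$ factors. A fixed point contributes $O(a\mathsf M)$. A cycle of length $l\ge2$ contributes $N^{1-l}$ times the normalized trace of a product of $l$ blocks of resolvents and bounded matrices. This is at most
\[
CN^{1-l}\bigl(1+a^{-\kappa(l-1)}\max_i|\im m_N(z_i)|\bigr)\lesssim a^l\mathsf M.
\]
The value of a polynomial at $0$ is a fixed linear combination of its values at finitely many positive integer points. Hence
\begin{equation}\label{eq:size}
|\G_0[\text{a product of $q$ entries of letters}]|\lesssim(a\mathsf M)^q.
\end{equation}

\emph{Step 2: integration by parts.} Let $\mathsf w,\mathsf w'$ be matrix products of letters, with $q$ letters in total, and let $\lambda$ be a functional of norm $O(1)$. We claim that
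\begin{equation}\label{eq:ibp}
\E\,\G_0\bigl[(\mathsf w\,\lambda(\wh\cD)\,\mathsf w')_{00}\wh F\bigr]=
\begin{cases}0&\text{if }q=0,\\ O\bigl(N^{-1}a^r\,\E\mathsf M^{r+q+1}\bigr)&\text{if }q\ge1.\end{cases}
\end{equation}
We may assume that $\lambda$ evaluates one matrix entry of one component of $\wh\cD$, at one test function $\varphi$.

For a component $j\ge1$, let $H$ be the corresponding $N\times N$ block of $\chi_f\chi_{f'}^\sharp\varphi(X_j)$. The second identity in \eqref{eq:wick} gives
\[
\G\bigl[\lambda(\wh\cD)_{ff'}\Theta\bigr]=N^{-2}\G[\partial_H^j\Theta]-N^{-2}\mathsf D^{-1}\sum_{b,b'}\partial^j_{E_{bb'}}\bigl(\mathsf D\,\G[H_{bb'}\Theta]\bigr).
\]
Here the term $\chi^\sharp(\partial L)\chi$ produces the quadratic part of $\wh\cD_j$, and the derivative of $\varphi(X_j)$ in $H$ produces the linear part. Take $\Theta=\mathsf w_{0f}\mathsf w'_{f'0}\wh F$ and sum over $f,f'$. All terms are then polynomials in $d$, since $\partial\log\mathsf D$ is linear in $d$. At $d=0$ this logarithmic derivative vanishes. The last term becomes a total derivative and has expectation zero.

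The derivation $N^{-2}\partial^j_H$ replaces an entry of $\wh\sigma_j(\varphi')$ by $N^{-1}$ times a difference of two products of two entries of $\wh\sigma$. The test functions in these products are $1$, $\varphi$, $\varphi'$ and $\varphi\varphi'$. The derivation kills $\wh\sigma(1)$, and hence $\wh F$. So \eqref{eq:ibp} follows from \eqref{eq:size}.

For the component $0$, we have $(\wh\cD_0)_{ff'}=\langle\chi_f\chi^\sharp_{f'}L(z_{f'})\rangle-\delta_{ff'}$. By the first identity in \eqref{eq:wick}, an entry of this matrix acts on $\Theta$ as $N^{-1}\chi_f\cdot\partial/\partial\chi_{f'}$. This replaces an entry of a letter by $N^{-1}$ times an entry of $\wh\sigma$. If $q=0$, then $f'=0$, and $\wh F$ does not contain $\chi_0$. Again \eqref{eq:ibp} follows from \eqref{eq:size}.

\emph{Step 3: elimination of the stable directions.} By \eqref{eq:D}, a functional of $\cQ(\bv,\bv)$ is a sum of a bounded number of products of two functionals of $\bv$. So \eqref{eq:elim} remains true for $\wh\bv$. It writes any letter as the sum of a scalar multiple of $\wh u$, products of two letters, and a term $\lambda(\wh\cD)$.

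Start from the letter $\wh z-E_N$. Substitute this identity for one letter at a time, in each word of length at most $\kappa$ that does not contain $\wh\cD$ and is not yet a power of $\wh u$. After a bounded number of steps,
\[
\wh z-E_N=\sum_{l=1}^\kappa\psi_l\,\wh u^{\,l}+\sum\mathsf w\,\lambda(\wh\cD)\,\mathsf w'+\sum(\text{words of length }\kappa+1),
\]
where $\mathsf w,\mathsf w'$ have at most $\kappa-1$ letters together. The same substitutions can be made on the scalar curve, where $\cD^N=0$. This shows that $\psi_l=\Psi_N^{(l)}(m_N^*)/l!$.

Take the $(0,0)$ entry, multiply by $\wh F$ and apply $\E\G_0$. Put $\wh s=\wh u/(\gamma a)$. By \eqref{eq:size}, \eqref{eq:ibp} and the choice of $m_N^*$, and because $N^{-1}=a^{\kappa+1}$,
\begin{equation}\label{eq:matrix}
\E\,\G_0\bigl[(\cP(\wh s)-w_0)_{00}\,\wh s_{11}\cdots\wh s_{rr}\bigr]=o(1)\,\E\mathsf M^{\kappa+r}+O\bigl(a\,\E\mathsf M^{\kappa+r+1}\bigr).
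\end{equation}
The last term is absorbed in the first, since $a\mathsf M=o(1)$ with overwhelming probability.

\emph{Step 4: evaluation.} For entries of $\wh s$, a cycle in Wick's expansion contributes the divided difference of $s=s_N$ at the corresponding points $w_f$. Summing over the permutations of two and of three factors gives
\begin{align*}
\G[(\wh s^{\,2})_{00}]&=s_0^2+\sum_fs[0,f],\\
\G[(\wh s^{\,3})_{00}]&=s_0^3+s[0,0,0]+\sum_fs[0,f](2s_0+s_f)+\sum_{f,f'}s[0,f,f'].
\end{align*}
Regard the $w_f$ as independent variables. By \eqref{eq:wick}, inserting a factor $\wh s_{ii}$ amounts to applying $s_i+\partial/\partial w_i$, where only the marked element $i$ is differentiated. After this has been done for $i=1,\dots,r$, every remaining sum over $\mathfrak F$ vanishes at $d=0$. So the left side of \eqref{eq:matrix} is the left side of \eqref{eq:Ai}, or minus the left side of \eqref{eq:Pe}.
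\end{proof}

\subsection{Proofs of Theorems \ref{thm:loop} and \ref{thm:main}}

\emph{Convergence.} Apply Proposition~\ref{prop:loop} with $w_0=w$ and $F=s_N(\bar w)^\kappa|s_N(w)|^{2l}$. The leading term is $\E|s_N(w)|^q$ with $q=2\kappa+2l$. Divided differences are $O(|s_N(w)|)$, so every other term is $O(1+\E|s_N(w)|^{q-1})$. By \eqref{eq:M}, the error is $o(1)(1+\E|s_N(w)|^q)$. Hence all moments of $s_N(w)$ are bounded in $N$.

Thus $s_N$ is tight for locally uniform convergence on $\C\setminus\R$, and every limit point solves the hierarchy. By Section~\ref{sec:unique}, $s_N$ converges in law to a limit that depends only on $\kappa$ and $\alpha$. So $\mathcal X_N$ converges as well. The number of its points in a bounded interval is $O(\im s_N(\ii))$, so its correlation measures also converge.

\emph{Identification.} It suffices to identify the limit in one model. We take $p=x_1+x_2$ and let $X_2$ be a standard GUE matrix. By eigenvalue rigidity \cite{EYY}, almost surely its eigenvalues satisfy Assumption~\ref{ass}, with $W_1(\mu_2^N,\mu_2)\le N^{-9/10}$ for large $N$. So we may condition on them. Replacing $\mu_2^N$ by the semicircle law changes $E_N$ by $o(a^\kappa)$ and $\alpha_N$ by $o(1)$.

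At an edge, let $X_1$ be a second GUE matrix. Then $P$ is a multiple of a GUE matrix, and the limit is the Airy process.

At a cusp, let $\mu_1$ be the uniform law on a dilate of $[-2,-1]\cup[1,2]$ with $\int t^{-2}\dd\mu_1=1$. Let $D_1$ consist of symmetric quantiles of $\mu_1$, multiplied by $c_N=1+O(N^{-1/2})$. Then $\Psi_N$ is given parametrically by $m=\int(t-\omega)^{-1}\dd\mu_1^N$ and $\Psi_N(m)=\omega-m$. So $E=0$ is a cusp, and every value of $\alpha$ arises from a suitable $c_N$. The matrix $P$ has the same spectral law as a GUE matrix plus $D_1$. By \cite[Theorem 2.3]{EKS}, the limit is the Pearcey process, with parameter determined by the rescaled gap $4(\alpha/3)^{3/2}$ if $\alpha\ge0$, and by the rescaled minimum $\pi^{-1}|\alpha|^{1/2}$ of the density if $\alpha<0$. That parameter is $\alpha$.

This proves Theorem~\ref{thm:loop} and the convergence of the point processes in Theorem~\ref{thm:main}.

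\emph{The extreme eigenvalue.} Let $\kappa=2$, let $\epsilon$ be small, and let $z=E_N+x+\ii a^2$ with $a^2\le x\le2\epsilon$. Put $\bv=(\sigma_N(z)-\sigma_N^*,z-E_N)$. By Lemma~\ref{lem:weak}, $\bv$ is small with overwhelming probability. We omit the negligible contribution of the complementary event.

Let $\ell$ be the $\zeta$-component of $\cM_N$. Since $\Psi_N'(m_N^*)=0$, we have $\ell\cL_N(\delta,0)=0$ for all $\delta$. So the $\sigma$-derivative of $\ell\cD^N$ is $O(\|\bv\|)$. Comparing \eqref{eq:elim} for $\bv$ and for the point of the curve with the same $u$, we find
\[
D:=|\Psi_N(m_N(z))-z|\lesssim|\ell\cD_N|+\|\bv\|\,\|\cD_N\|.
\]
For even $q$, put $\mathsf X_q=\|\bv\|_q$ and $\mathsf Y_q=\|\im m_N(z)\|_q+a^4\lesssim\mathsf X_q$. By \eqref{eq:noise1} and \eqref{eq:noise2},
\[
\|\cD_N\|_q\lesssim a,\qquad\|\cD_N\|_{2q}\lesssim a\mathsf Y_q^{1/2},\qquad\|\ell\cD_N\|_q\lesssim a(\mathsf X_q\mathsf Y_q)^{1/2}.
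\]
Since $|u(\bv)|^2\lesssim x+D$, \eqref{eq:lin} gives $\mathsf X_q^2\lesssim x+a\mathsf X_q$. Hence $\mathsf X_q\lesssim x^{1/2}$ for all $q$, and $\|D\|_q\lesssim ax^{1/4}\mathsf Y_q^{1/2}$.

Near $m_N^*$, the function $\Psi_N-E_N$ is the square of a univalent function that is real on $\R$. Both square roots of a number within distance $D$ of $x+\ii a^2$ have imaginary part $O(x^{-1/2}(a^2+D))$. So $\im m_N(z)\lesssim x^{-1/2}(a^2+D)$, and
\[
\mathsf Y_q\lesssim a^2x^{-1/2}+ax^{-1/4}\mathsf Y_q^{1/2},\qquad\text{whence}\qquad\mathsf Y_q\lesssim a^2x^{-1/2}.
\]
An eigenvalue within $a^2$ of $E_N+x$ forces $\im m_N(z)\ge a/2$. Taking $q=4$, this has probability $O((a^2/x)^2)$. Sum over the integer multiples $x$ of $a^2$ between $Ka^2$ and $2\epsilon$. The probability of an eigenvalue in $[E_N+Ka^2,E+\epsilon]$ is then $O(1/K)$. Together with the convergence to the Airy process, this gives the Tracy--Widom law for the largest eigenvalue below $E+\epsilon$.

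Finally, suppose that $E=\max\supp\nu$. By strong asymptotic freeness \cite{CM}, $P$ has no eigenvalue above $E+\epsilon$ with probability tending to one. This completes the proof. \qed

\end{document}
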